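# Stable solutions with general nonlinearities: singularities from dimension 3, and global estimates up to dimension 9

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stable $W^{1,2}$ solutions of $-\Delta u=f(u)$ are known to be locally bounded in dimensions $n\le 9$ if $f$ is convex or $u$ is radial. We show that this fails in general, already in dimension 3. In every bounded domain of $\mathbb R^n$, $n\ge3$, we construct a strictly stable finite-energy solution that blows up on a Cantor set of dimension $n-2$. The nonlinearity is smooth, positive and superlinear. In contrast, we prove that for $n\le9$ classical stable solutions satisfy a Hölder estimate up to the boundary of any $C^3$ domain, with no sign, monotonicity or convexity assumption on $f$. Consequently, extremal solutions are bounded for $n\le 9$ even when neither $f$ nor the domain is convex.

## 1. Introduction

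Let $\Omega\subset\mathbb R^n$ be a bounded domain and let $f:\mathbb R\to\mathbb R$ be locally Lipschitz. We consider
$$-\Delta u=f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
Write $F(t)=\int_0^tf$ and $f'(t)=\liminf_{h\to0}(f(t+h)-f(t))/h$. A *weak solution* is a function $u\in W^{1,2}_0(\Omega)$ with $f(u)\in L^1_{\rm loc}$ that satisfies the equation in distributions. A *classical solution* belongs to $C^2(\Omega)\cap C(\overline\Omega)$. A solution is *stable* if $f'(u)\in L^1_{\rm loc}$ and
$$Q(\xi):=\int_\Omega\big(|\nabla\xi|^2-f'(u)\xi^2\big)\ge0\qquad\text{for all }\xi\in C^{0,1}_c(\Omega).$$

For $n\ge10$, the function $-2\log|x|$ is an unbounded stable weak solution in $B_1$, with $f(t)=2(n-2)e^t$. Brezis [B] asked, for extremal solutions, whether there is something "sacred" about dimension 10.

### Known results

*Interior estimates for classical solutions.* Cabré, Figalli, Ros-Oton and Serra [CFRS] proved a Hölder estimate for $n\le9$ and $f\ge0$. For arbitrary $f$, estimates were obtained by Cabré [C1] for $n\le4$, by Peng, Zhang and Zhou [PZZ] for $n\le5$, and recently by Huang, Zhou and Zou [HZZ] for $n\le9$.

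*Boundary estimates.* In $C^3$ domains, [CFRS] proves a global Hölder estimate for $n\le 9$ when $f$ is nonnegative, nondecreasing and convex. The quantitative proof in [C2] and Erneta's extension to $C^{1,1}$ domains [E2] use the same three hypotheses. In convex domains, moving planes give an $L^\infty$ bound for all $f\ge0$ [CFRS].

*Weak solutions.* Let $n\le9$. Radial stable weak solutions are bounded for every $f$ (Cabré and Capella [CC]). Stable weak solutions are bounded in $C^3$ domains under the three hypotheses above [CFRS], and locally bounded whenever $f$ is convex [HZZ]. Brezis and Vázquez [BV] found singular stable distributional solutions in low dimensions, but these are not in $W^{1,2}$. To my knowledge, no unbounded stable $W^{1,2}$ solution was known in any dimension $n\le9$.

The paper [PZZ] asks whether nonnegativity of $f$ is needed for the boundedness of stable $W^{1,2}_0$ solutions, and for global a priori estimates (see its introduction and Remark 1.4(iii)). For general nonlinearities, these two problems turn out to have opposite answers.

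### New results

**Theorem A.** *Let $n\ge3$, let $\Omega\subset\mathbb R^n$ be any bounded domain, and let $0<\delta<1$. There exist $f\in C^\infty(\mathbb R)$, with $f(t)\ge ce^t$ for some $c>0$, and a positive weak solution $u\in W^{1,2}_0(\Omega)$ of (1.1) such that:*

1. *$f(u)$, $f'(u)$ and $F(u)$ belong to $L^1(\Omega)$;*
2. *$\int_\Omega f'(u)\xi^2\le\delta\int_\Omega|\nabla\xi|^2$ for all $\xi\in C_c^{0,1}(\Omega)$;*
3. *there is a Cantor set $\Sigma\subset\Omega$ of Hausdorff dimension $n-2$ such that $u$ is smooth in $\Omega\setminus\Sigma$ and $u(x)\to+\infty$ as $x\to\Sigma$.*

*The restriction $n\ge3$ is sharp: if $n=2$ and $f\in C^1$, every weak solution with $f(u),f'(u)\in L^1(\Omega)$ is bounded.*

So for finite-energy stable solutions with general $f$, the critical dimension is 3 rather than 10. This is true even in the class $f\ge0$, where the a priori estimate of [CFRS] holds. In particular, for $n\le9$ our solution is not an $L^1_{\rm loc}$ limit of classical stable solutions with nonnegative nonlinearities.

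**Theorem B.** *Let $n\le9$, let $\Omega\subset\mathbb R^n$ be a bounded $C^3$ domain, and let $f$ be any locally Lipschitz function. Every classical stable solution of (1.1) satisfies*
$$\|u\|_{C^\alpha(\overline\Omega)}\le C\|\nabla u\|_{L^2(\Omega)}\le C^2\|f(u)\|_{L^1(\Omega)},$$
*where $\alpha>0$ depends only on $n$, and $C$ only on $\Omega$.*

Both $f$ and $u$ may change sign. The range $n\le9$ is optimal, by the minimal solutions converging to $-2\log|x|$. The right-hand side cannot be replaced by $C\|u\|_{L^1}$, as $f(t)=\lambda(1-t)$ with $\lambda\to\infty$ shows. The authors of [HZZ] announce, without statements, forthcoming work on boundary regularity for sign-changing $f$, which may overlap with Theorem B.

**Corollary C.** *Let $n\le 9$ and let $\Omega$ be a bounded $C^3$ domain.*

1. *If $f\in C^1([0,\infty))$ is positive and nondecreasing, and $f(t)/t\to\infty$, then the extremal solution of $-\Delta u=\lambda f(u)$, $u|_{\partial\Omega}=0$, is classical.*
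2. *If $f$ is convex, with no sign or monotonicity assumption, then every stable weak solution of (1.1) is classical.*

Thus, for weak solutions, convexity alone suffices, while positivity does not. I do not know whether monotonicity alone suffices.

### Methods

For Theorem A, we repeatedly replace a uniformly charged sphere by many tiny spheres, at the critical scaling familiar from homogenization [CM]. Each generation raises the solution by one unit, and the total charge decays geometrically, so the energy is finite. The solution is almost constant inside each sphere. We make $f$ decrease steeply at these values, and this gives stability.

For Theorem B, we use the test function of [CFRS] and keep the nonnegative term $Q(\xi)$. We show that this term controls $\Delta u$ in $H^{-1}$ on every Whitney ball, up to a small error. Hardy's inequality then lets us sum up to the boundary, so no boundary Hessian estimate is needed. Our Lemma 3.2 shares ingredients with the interior rigidity argument of [HZZ]: a divergence representation, the weak $(1,1)$ inequality, and the field $|\nabla u|\nabla u$. It applies near the boundary because it needs no smallness of the radial derivative itself.

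## 2. Proof of Theorem A

Until §2.7 we assume $n\ge3$. Let $\Gamma>0$ be the fundamental solution of $-\Delta$. We identify radial functions with their profiles. If $\sigma$ is the uniform probability measure on $\mathbb S^{n-1}$, Newton's theorem gives
$$P(x):=\min\{1,|x|^{2-n}\}=\int|x-y|^{2-n}\,d\sigma(y).$$

### 2.1. Discretizing a sphere

**Lemma 2.1.** *There are $c>0$ and a sequence of finite sets $\Lambda\subset\mathbb S^{n-1}$, with $N=\#\Lambda\to\infty$, such that $\Lambda$ is $cN^{-1/(n-1)}$-separated and*
$$\frac1N\sum_{y\in\Lambda\setminus\{y(x)\}}|x-y|^{2-n}\longrightarrow P(x)\quad\text{uniformly in }x\in\mathbb R^n.$$
*Here $y(x)$ is any point of $\Lambda$ nearest to $x$.*

*Proof.* Given $l\ge3$, choose finitely many disjoint closed caps of diameter less than $1/l$ and total measure at least $1-1/l$. If $c_0=c_0(n)$ is small, a maximal $c_0M^{-1/(n-1)}$-separated subset of a cap $E$ has at least $M\sigma(E)$ points. Keep $\lfloor M\sigma(E)\rfloor$ of them in each cap. Taking $M=M(l)$ large, we obtain sets $\Lambda$ with the required separation, whose uniform probability measures converge weakly to $\sigma$.

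Put $\ell=cN^{-1/(n-1)}$. Every $y\in\Lambda\setminus\{y(x)\}$ satisfies $|x-y|\ge\ell/2$. Also $\#(\Lambda\cap B_t(x))\le CNt^{n-1}$ for $t\ge\ell/2$. By a dyadic decomposition, the terms with $|x-y|<s$ contribute at most $Cs$ to the normalized sum. The same bound holds for the integral.

For fixed $s$, the kernels $\max\{|x-y|,s\}^{2-n}$ are uniformly bounded and equi-Lipschitz in $y$. Their averages therefore converge uniformly in $x$, and omitting one point changes them by at most $s^{2-n}/N$. Let $N\to\infty$ and then $s\to0$. ∎

### 2.2. The building block

Fix $g\in C_c^\infty((\frac23,\frac43))$ with $g\ge0$, $g(1)>0$ and
$$\int_{\mathbb R^n}g'(P)\,dx=-|B_3|. \tag{2.1}$$
Such a $g$ exists. Indeed, the integral equals
$$|B_1|\,g'(1)+c_n\int_{2/3}^1g'(t)\,t^{-\frac{2n-2}{n-2}}\,dt,$$
and the second term is at most $C(n)\|g\|_\infty$ after an integration by parts. Take $0\le g\le1$ with $g'(1)$ very negative, and multiply by a positive constant.

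In this section, $C$ and the constants in $O(\cdot)$ depend only on $n$, $g$ and $\Omega$. It suffices to treat small $\delta$. We put $\varepsilon=\delta^2$.

The functions $g(P)$ and $g'(P)$ are radial and vanish outside $B_{3/2}$. Define the radial Lipschitz functions
$$G=\Gamma*g(P),\qquad w=\Gamma*\big(g'(P)+\mathbf 1_{B_3}\big).$$
By Newton's theorem and (2.1), outside $B_3$ we have $w=0$ and $G=\mu|x|^{2-n}$ for some $\mu>0$. In particular $C^{-1}P\le G\le CP$. Set
$$a=1-\varepsilon G(1),\qquad U=aP+\varepsilon G,\qquad \theta=\frac a{a+\varepsilon\mu}\in(0,1).$$
Then $U$ is $C$-Lipschitz, and
$$U(1)=1,\qquad |U-P|\le C\varepsilon P,\qquad U=\frac a\theta|x|^{2-n}\ \text{ for }|x|\ge3.$$

Take $\Lambda$ from Lemma 2.1 and define $r$ by $Nr^{n-2}=\theta$. Then $r=o(N^{-1/(n-1)})$. So for large $N$ and $y\ne y(x)$ we have $U((x-y)/r)=\frac aN|x-y|^{2-n}$. Hence, uniformly in $x$ as $N\to\infty$,
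$$\sum_{y\in\Lambda}U\Big(\frac{x-y}r\Big)=U\Big(\frac{\operatorname{dist}(x,\Lambda)}r\Big)+aP(x)+o(1). \tag{2.2}$$

### 2.3. The Cantor set

Assume $0\in\Omega$. Let $S_0=\{0\}$, and choose $r_0>0$ with $\overline B_{r_0/\varepsilon}\subset\Omega$. Inductively, choose a set $\Lambda_j$ from Lemma 2.1, with $N_j$ points, and put
$$S_j=S_{j-1}+r_{j-1}\Lambda_j,\qquad r_j=r_{j-1}(\theta/N_j)^{1/(n-2)},\qquad t_j=\sqrt{r_j/r_{j-1}}.$$
We use the notation
$$d_j=\operatorname{dist}(\cdot,S_j),\qquad A_j=\{d_j<3r_j\},\qquad [\psi]_j(x)=\sum_{z\in S_j}\psi\Big(\frac{x-z}{r_j}\Big).$$
We also set $K_0=\mathbb R^n$ and $K_j=\{d_j\le t_jr_{j-1}\}$ for $j\ge1$.

At step $j\ge1$, take $N_j$ so large that:

* **(a)** the closed balls $\overline B_{3r_j}(z)$, $z\in S_j$, are disjoint, and $t_j\le2^{-j}\varepsilon$;
* **(b)** the function $E_j:=[U]_j-U(d_j/r_j)-a[P]_{j-1}$ satisfies $|E_j|\le2^{-j}\varepsilon$ on $\mathbb R^n$;
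* **(c)** $(r_{j-1}^{-2}+e^j)\,|K_j|^{1/n}\le2^{-j}\varepsilon$.

Condition (a) can be met because $\Lambda_j$ is separated. For (b), rescale (2.2) and sum over $z\in S_{j-1}$. The spheres $\partial B_{r_{j-1}}(z)$ are at mutual distance at least $4r_{j-1}$. So the first term on the right of (2.2) is uniformly $o(1)$ for all of the sets $z+r_{j-1}\Lambda_j$ except the one nearest to $x$. For (c), note that $K_j$ lies in a shrinking neighbourhood of these finitely many spheres.

By (a), $\overline A_j\subset K_j\subset A_{j-1}$. Thus $\Sigma=\bigcap_jK_j$ is a Cantor set in $\Omega$. Moreover,
$$\#S_j\cdot r_j^{n-2}=\theta^jr_0^{n-2}, \tag{2.3}$$
so $\mathcal H^{n-2}(\Sigma)=0$. For $j\ge1$ we also have
$$|d_{j-1}/r_{j-1}-1|\le t_j\ \text{ on }K_j,\qquad d_j/r_j\ge1/t_j\ \text{ outside }K_j. \tag{2.4}$$

### 2.4. An approximate solution

Define
$$\rho=\varepsilon\sum_{j\ge0}r_j^{-2}[g(P)]_j,\qquad V=\varepsilon\sum_{j\ge0}r_j^{-2}[g'(P)]_j,\qquad q=\varepsilon\sum_{j\ge0}r_j^{-2}\mathbf 1_{A_j},$$
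$$b=\varepsilon\mathbf 1_\Omega+\sum_{j\ge1}(r_{j-1}^{-2}+e^j)\mathbf 1_{K_j}.$$
Then $\rho\ge0$ and $\rho+|V|\le Cq$. By (2.3), $q\in L^1$. By (c), $\|b\|_{L^n}\le C\varepsilon$. Introduce the potentials
$$v=\Gamma*\rho=\varepsilon\sum_{j\ge0}[G]_j,\qquad Y=\varepsilon\Big(\sum_{j\ge0}[w]_j-w(1)v\Big),\qquad Z=\Gamma*b.$$
The function $v$ is our approximate solution, and $Y,Z$ will be used to build barriers.

**Lemma 2.2.** *For every $j\ge0$,*
$$v=j+P(d_j/r_j)+O(\varepsilon)\quad\text{on }K_j\setminus K_{j+1}. \tag{2.5}$$
*The functions $v,Y,Z$ belong to $W^{1,2}(\Omega)$, and in $\Omega$*
$$|Y|+|Z|\le C\varepsilon,\qquad-\Delta Y\ge V+\tfrac12q. \tag{2.6}$$
*There is a constant $C_*$, depending on the construction, such that*
$$\int_\Omega(q+b)|\xi|\le C_*\|\nabla\xi\|_{L^2}\qquad\text{for all }\xi\in W^{1,2}_0(\Omega). \tag{2.7}$$

*Proof.* Since $[U]_i=a[P]_i+\varepsilon[G]_i$, the definition of $E_i$ gives the telescoping identity
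$$\varepsilon\sum_{i=0}^k[G]_i+a[P]_k=\sum_{i=0}^kU(d_i/r_i)+\sum_{i=1}^kE_i. \tag{2.8}$$
Let $x\in K_j\setminus K_{j+1}$. For $k>j$ we have $d_k(x)\ge\operatorname{dist}(x,K_{j+1})>0$, so $[P]_k(x)\to0$ by (2.3). By (2.4),
$$U(d_i/r_i)=1+O(t_{i+1})\ \text{ for }i<j,\qquad U(d_i/r_i)=O(t_i)\ \text{ for }i>j.$$
Letting $k\to\infty$ in (2.8) and using (a) and (b) gives (2.5).

Similarly, $[w]_i(x)=w(d_i/r_i)$ equals $w(1)+O(t_{i+1})$ for $i<j$, is $O(1)$ for $i=j$, and vanishes for $i>j$. So $\sum_i[w]_i(x)=jw(1)+O(1)$. Together with (2.5), this gives $Y=O(\varepsilon)$. Hölder's inequality gives $Z=O(\varepsilon)$. Next,
$$Y=\Gamma*\big(V+q-\varepsilon w(1)\rho\big),$$
which yields the second part of (2.6) for small $\varepsilon$.

On $K_j\setminus K_{j+1}$ we have $v\le j+2\le b+2$ and $q\le r_j^{-2}\mathbf 1_{A_j}+b$. Hence, by (2.3),
$$\int qv\le\sum_j(j+2)r_j^{-2}|A_j|+\int b(b+2)<\infty.$$
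Since $\Gamma*\mathbf 1_{B_3}\le CG$, we have $\Gamma*q\le Cv$. So $q$ has finite Newtonian energy $\int q\,(\Gamma*q)$. Together with $b\in L^2$, this proves (2.7) and shows that $v,Y,Z\in W^{1,2}(\Omega)$. ∎

We now define the nonlinearity:
$$f(t)=\varepsilon e^t+\varepsilon\sum_{i\ge0}r_i^{-2}g(t-i).$$
The sum is locally finite. So $f$ is smooth, and $f(t)\ge\varepsilon e^t$.

**Lemma 2.3.** *There is $C_0=C_0(n,g,\Omega)$ such that, in $\Omega\setminus\Sigma$ and for $|s|\le\frac1{10}$,*
$$|f'(v+s)-V|\le C_0(\varepsilon+|s|)q+C_0b, \tag{2.9}$$
$$|f(v+s)-\rho-sV|\le C_0(\varepsilon+s^2)q+C_0b. \tag{2.10}$$
*Moreover, $(|f|+|f'|+|F|)(v+s)\le C(q+b)$.*

*Proof.* Let $x\in\Omega\cap K_j\setminus K_{j+1}$ and $t=v(x)+s$. By (2.5),
$$|t-j-P(d_j/r_j)|\le C\varepsilon+|s|\le\tfrac15 .$$
In particular $\varepsilon e^t\le Cb$. We compare the series for $f(t)$ and $\rho(x)$ term by term, and likewise those for $f'(t)$ and $V(x)$.

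* The terms with $i>j$ vanish.
* The terms with $i<j$ have total size at most $C\sum_{i<j}r_i^{-2}\le Cb$.
* If $x\notin A_j$, the terms with $i=j$ vanish, because $t-j\le\frac13+\frac15<\frac23$. If $x\in A_j$, they differ by at most $C(\varepsilon+|s|)\varepsilon r_j^{-2}$.

This proves (2.9) and the bound $|f(v)-\rho|\le C\varepsilon q+Cb$. Integrating in $s$ gives (2.10). The same three cases give the last assertion. ∎

### 2.5. The exact solution

Put
$$h=\delta(1+Y)+C_0Z.$$
By (2.6), $h=\delta+O(\varepsilon)$. In particular $\delta/2\le h\le2\delta$. Recall that $\varepsilon=\delta^2$. For small $\delta$, (2.10) and (2.6) give
$$\pm\big(f(v\pm h)-\rho\big)\le\delta V+C\varepsilon q+C_0b\le\delta V+\tfrac\delta2q+C_0b\le-\Delta h.$$
Hence $\overline u=v+h$ is a supersolution and $\underline u=v-h$ is a subsolution of the equation. We have $\overline u>0$. Outside $B_{r_0/\varepsilon}$, (2.5) gives $v=O(\varepsilon)$, so $\underline u<0$ there.

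Let
$$\tilde f(x,t)=f\big(\max\{\underline u(x),\min\{t,\overline u(x)\}\}\big).$$
Then $0<\tilde f\le C(q+b)$. Since $\min\{\tilde f,k\}$ is bounded, direct minimization gives $u_k\in W^{1,2}_0(\Omega)$ with
$$-\Delta u_k=\min\{\tilde f(x,u_k),k\}.$$
By (2.7), the $u_k$ are bounded in $W^{1,2}_0$. A subsequence converges weakly and almost everywhere to some $u$. By dominated convergence, $-\Delta u=\tilde f(x,u)$.

The Laplacians of $u$, $\overline u$ and $\underline u$ are bounded in absolute value by $C(q+b)$. By (2.7), we may therefore test with any function in $W^{1,2}_0$. The signs of $\overline u$ and $\underline u$ near $\partial\Omega$ show that $(u-\overline u)_+$ and $(\underline u-u)_+$ belong to $W^{1,2}_0$. Thus
$$\int|\nabla(u-\overline u)_+|^2=\int\big(f(\overline u)+\Delta\overline u\big)(u-\overline u)_+\le0,$$
so $u\le\overline u$. In the same way $u\ge\underline u$.

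Consequently $u$ is a weak solution of (1.1), and
$$|u-v|\le2\delta .$$
It is positive because $f>0$. Assertion 1 follows from Lemma 2.3. By (2.5), $u$ is locally bounded, hence smooth, in $\Omega\setminus\Sigma$. Also $u\ge j-1$ on $A_j\setminus\Sigma$, and $A_j$ is a neighbourhood of $\Sigma$. So $u\to+\infty$ at $\Sigma$.

### 2.6. Stability and the dimension of $\Sigma$

Let
$$\varphi=1+\delta^{-1}(Y+2C_0Z).$$
By Lemma 2.2, $\varphi\in W^{1,2}(\Omega)$ and $\varphi=1+O(\delta)$. By (2.9) and (2.6), for small $\delta$,
$$f'(u)\varphi\le V+C\delta q+2C_0b\le-\delta\Delta\varphi .$$
Testing with $\xi^2/\varphi$, where $\xi\in C_c^{0,1}(\Omega)$, gives
$$\int f'(u)\xi^2\le\delta\int\Big(\frac{2\xi\,\nabla\xi\cdot\nabla\varphi}\varphi-\frac{\xi^2|\nabla\varphi|^2}{\varphi^2}\Big)\le\delta\int|\nabla\xi|^2 .$$
This is assertion 2. Note that $\xi$ need not vanish near $\Sigma$.

We already know that $\dim\Sigma\le n-2$. Let $\nu$ be the probability measure on $\Sigma$ that, for every $j$, gives equal mass to the balls forming $A_j$. By (2.8), $[P]_j\le C(j+1)$.

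Let $r_j\le r<r_{j-1}$. Each ball of $A_j$ that meets $B_r(x)$ contributes at least $(r_j/4r)^{n-2}$ to $[P]_j(x)$. Using (2.3), we get
$$\nu(B_r(x))\le C(j+1)\theta^{-j}(r/r_0)^{n-2}.$$
By (a), $r<2^{-j(j-1)}r_0$. Hence $\sup_{x,\,r<r_0}r^{-s}\nu(B_r(x))<\infty$ for every $s<n-2$. The mass distribution principle gives $\dim\Sigma=n-2$.

### 2.7. Dimension two

Let $n=2$ and $f\in C^1$, and let $u$ be a weak solution with $f(u),f'(u)\in L^1(\Omega)$. For $t>0$ put
$$m(t)=|\{u>t\}|,\qquad J(t)=\int_{\{u>t\}}|f(u)|.$$
Testing with truncations of $u$ and using the isoperimetric inequality gives Talenti's inequality [T]: $4\pi m\le-m'J$ almost everywhere. Since $J$ is nonincreasing,
$$J(t)\le|f(t)|m(t)+\int_t^\infty|f'(s)|m(s)\,ds\le|f(t)|m(t)+\frac{J(t)}{4\pi}\int_{\{u>t\}}|f'(u)|.$$
So $J\le2|f|m$ for large $t$. For almost every large $t$ with $J(t)>0$, it follows that
$$-J'=-|f|m'\ge4\pi|f|m/J\ge2\pi .$$
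Thus $J$ vanishes for large $t$, and then so does $m$. The same argument applies to $-u$. Theorem A is proved. ∎

## 3. An almost-harmonicity lemma

In this section $u$ is a $C^2$ stable solution of $-\Delta u=f(u)$ in an open set, and $L=\Delta+f'(u)$. Then $u\in W^{3,p}_{\rm loc}$ for all $p<\infty$, and $Lu_i=0$ for $u_i=\partial_iu$. Constants $C$ are dimensional.

By stability, there is a positive solution $\phi\in W^{2,p}_{\rm loc}$ of $L\phi=0$. This is standard [FS]: in each component, solve with boundary value 1 on an exhaustion, normalize at a point, and use Harnack's inequality. Fix any such $\phi$ and define
$$D\xi=\nabla\xi-\xi\,\nabla\log\phi .$$
Then $D(\psi\xi)=\psi D\xi+\xi\nabla\psi$. For $\xi,\zeta\in W^{1,2}_{\rm loc}$ with $\zeta$ compactly supported, integration by parts gives
$$\int D\xi\cdot D\zeta=\int\big(\nabla\xi\cdot\nabla\zeta-f'(u)\xi\zeta\big). \tag{3.1}$$
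Hence, for locally Lipschitz $\xi$ and $v\in W^{2,2}_{\rm loc}$,
$$\xi\,Lv=\operatorname{div}(\xi\,Dv)-D\xi\cdot Dv. \tag{3.2}$$

Put $\mathcal A^2=\sum_i|Du_i|^2$. Taking $\xi=u_i$ and $\zeta=u_i\psi^2$ in (3.1) gives a form of the Sternberg–Zumbrun inequality [SZ]:
$$\int\mathcal A^2\psi^2\le4\int|\nabla u|^2|\nabla\psi|^2\qquad\text{for }\psi\in C_c^\infty. \tag{3.3}$$

Let $\nu=\nabla u/|\nabla u|$, with $\nu=e_1$ where $\nabla u=0$. If $\tau\perp\nu$, then $\nabla^2u\,\tau=\sum_i\tau_iDu_i$. So, in an orthonormal frame containing $\nu$, every entry of $\nabla^2u$ other than $u_{\nu\nu}$ is bounded by $\mathcal A$. Therefore
$$\nabla^2u=\Delta u\;\nu\otimes\nu+T,\qquad\operatorname{tr}T=0,\qquad|T|\le C\mathcal A. \tag{3.4}$$

The next lemma is a version of Allard's strong constancy lemma [A]. The proof follows an argument in [DR].

**Lemma 3.1.** *Let $n\ge3$, and let $w_k\ge0$ be bounded in $L^1_{\rm loc}(B_2)$. Suppose that*
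$$\partial_jw_k=\operatorname{div}Y_{k,j}+z_{k,j}\qquad(j=1,\dots,n),$$
*where $Y_{k,j}\in L^2_{\rm loc}$, $Y_{k,j}\to0$ in $L^1_{\rm loc}$, and $z_{k,j}$ is bounded in $L^1_{\rm loc}$. Then a subsequence of $w_k$ converges in $L^1_{\rm loc}(B_2)$.*

*Proof.* Multiplying by a nonnegative cutoff preserves the hypotheses. So we may assume that all functions are supported in a fixed compact set. Then $w_k=a_k+b_k$, where
$$a_k=-\sum_j\partial_j\Gamma*z_{k,j},\qquad b_k=-\sum_j\partial_j\operatorname{div}(\Gamma*Y_{k,j}).$$
Since $\nabla\Gamma\in L^1_{\rm loc}$, a subsequence of $a_k$ converges in $L^1_{\rm loc}$. The $b_k$ tend to zero in distributions. They also tend to zero in measure, by the Calderón–Zygmund weak $(1,1)$ inequality.

Since $w_k\ge0$, we have $(b_k)_-\le|a_k|$. By Vitali's theorem, $(b_k)_-\to0$ in $L^1_{\rm loc}$. For $0\le\psi\in C_c^\infty$ we conclude that
$$\int\psi|b_k|=\int\psi b_k+2\int\psi(b_k)_-\to0. \qquad∎$$

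For a $C^2$ vector field $X$ and $v=X\cdot\nabla u$, we have
$$Lv=2\nabla X:\nabla^2u+\Delta X\cdot\nabla u. \tag{3.5}$$
Below, $H^{-1}$ carries the norm dual to $\|\nabla\cdot\|_{L^2}$.

**Lemma 3.2.** *Let $n\ge3$. For every $\varepsilon>0$ there is $\delta=\delta(n,\varepsilon)>0$ with the following property. Let $u$ be a $C^2$ stable solution in $B_2$, for any $f$, and let $\phi$ be as above. If $|\nabla X-I|+|\nabla^2X|\le\delta$ in $B_2$ and $v=X\cdot\nabla u$, then*
$$\|\Delta u\|_{H^{-1}(B_1)}\le\varepsilon\|\nabla u\|_{L^2(B_2)}+\delta^{-1}\|Dv\|_{L^2(B_2)}.$$

No bound on $|X|$ is assumed.

*Proof.* Suppose the claim fails for some $\varepsilon$ and every $\delta=1/k$. Multiplying the counterexamples $u_k$ by positive constants, we may assume that $\|\nabla u_k\|_{L^2(B_2)}=1$. Then
$$\varepsilon\le\|\Delta u_k\|_{H^{-1}(B_1)}\le1,\qquad\|Dv_k\|_{L^2(B_2)}\le1/k,$$
where $D$ also depends on $k$. By (3.3) and (3.4), $\mathcal A_k$ and $T_k$ are bounded in $L^2_{\rm loc}(B_2)$.

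*Step 1.* Let $H:\mathbb R^n\to\mathbb R$ be positively 1-homogeneous and smooth away from 0. We claim that
$$H(\nabla u_k)\Delta u_k=\operatorname{div}Y_k+y_k,\qquad Y_k,\,y_k\to0\ \text{ in }L^1_{\rm loc}. \tag{3.6}$$
By (3.4) and (3.5),
$$Lv_k=2(\nu_k\cdot\nabla X_k\,\nu_k)\Delta u_k+R_k,\qquad R_k=2(\nabla X_k-I):T_k+\Delta X_k\cdot\nabla u_k,$$
and $R_k\to0$ in $L^2_{\rm loc}$. Set $\xi_k=\tilde H_k(x,\nabla u_k)$, where
$$\tilde H_k(x,p)=\frac{H(p)|p|^2}{2\,p\cdot\nabla X_k(x)p},\qquad \tilde H_k(x,0)=0.$$
The function $\xi_k$ is locally Lipschitz. Since $\tilde H_k$ is 1-homogeneous in $p$, Euler's identity gives
$$D\xi_k=\nabla_x\tilde H_k+\sum_i\partial_{p_i}\tilde H_k\;D(\partial_iu_k)\quad\text{on }\{\nabla u_k\ne0\}.$$
Almost everywhere else, $D\xi_k=0$. So $\xi_k$ and $D\xi_k$ are bounded in $L^2_{\rm loc}$. By (3.2),
$$H(\nabla u_k)\Delta u_k=\xi_k(Lv_k-R_k)=\operatorname{div}(\xi_kDv_k)-D\xi_k\cdot Dv_k-\xi_kR_k .$$
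This proves (3.6), with each $Y_k$ locally bounded.

*Step 2.* Let $\Psi$ be positively 2-homogeneous and smooth away from 0. By (3.4) and Euler's identity,
$$\partial_j\big(\Psi(\nabla u_k)\big)=H_j(\nabla u_k)\Delta u_k+\sum_i\Psi_{p_i}(\nabla u_k)(T_k)_{ij},\qquad H_j(p)=\frac{2\Psi(p)p_j}{|p|^2}. \tag{3.7}$$
If $\Psi\ge0$, then (3.6) and Lemma 3.1 show that $\Psi(\nabla u_k)$ is precompact in $L^1_{\rm loc}$.

Apply this to $|p|^2$ and to $|p|^2+|p|p_i$. Along a subsequence, $|\nabla u_k|\nabla u_k$ converges in $L^1_{\rm loc}$. Since $|p-p'|^2\le2\big||p|p-|p'|p'\big|$, the gradients $\nabla u_k$ converge in $L^2_{\rm loc}$ to a field $W$. We may also assume that $T_k\rightharpoonup T$ in $L^2_{\rm loc}$, with $\operatorname{tr}T=0$.

*Step 3.* Apply (3.7) to the components of $\mathbf\Psi(p)=|p|p$, and pass to the limit using (3.6). This gives
$$\partial_j\big(\mathbf\Psi(W)\big)=\sum_i\mathbf\Psi_{p_i}(W)T_{ij}\in L^1_{\rm loc}.$$
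Compose with the smooth Lipschitz map $z\mapsto z(|z|^2+\tau)^{-1/4}$, where $\tau>0$. By the chain rule, the same identity holds with $\mathbf\Psi$ replaced by
$$\Theta_\tau(p)=p|p|(|p|^4+\tau)^{-1/4}.$$
As $\tau\to0$, we have $\Theta_\tau(p)\to p$. The differentials of $\Theta_\tau$ are uniformly bounded and converge to $\mathbf 1_{\{p\ne0\}}I$. Hence $\partial_jW_i=\mathbf 1_{\{W\ne0\}}T_{ij}$, and so $\operatorname{div}W=0$. It follows that
$$\|\Delta u_k\|_{H^{-1}(B_1)}\le\|\nabla u_k-W\|_{L^2(B_1)}\to0,$$
a contradiction. ∎

## 4. Proof of Theorem B

Let $3\le n\le9$, and let $\kappa>0$ be small. We treat two cases together.

* *Interior case:* $\mathcal O=B_3$ and $X=x$.
* *Boundary case:* $\mathcal O=B_3\cap\{x_n>\gamma(x')\}$, where $\gamma\in C^3$, $\gamma(0)=0$, $\nabla\gamma(0)=0$ and $|\nabla^2\gamma|+|\nabla^3\gamma|\le\kappa$ for $|x'|\le3$. Here we take
$$X=x+(x'\cdot\nabla\gamma-\gamma)e_n .$$
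This field is tangent to the graph of $\gamma$, since $X\cdot\nabla(x_n-\gamma)=x_n-\gamma$.

In both cases,
$$|X-x|\le C\kappa|x|,\qquad|\nabla X-I|+|\nabla^2X|\le C\kappa. \tag{4.1}$$

Let $u\in C^2(\overline{\mathcal O})\cap W^{3,2}(\mathcal O)$ be a stable solution. In the boundary case, assume that $u=0$ on the graph, so that $v=X\cdot\nabla u$ also vanishes there. These hypotheses are preserved by the rescaling $u(rx)$, $\gamma(rx')/r$, $X(rx)/r$, for $r\le1$.

Fix $\phi$ on $\mathcal O$ as in Section 3. Write $\mathcal O_r=\mathcal O\cap B_r$, $\partial_ru=\frac{x}{|x|}\cdot\nabla u$, and
$$\mathcal I(r)=\int_{\mathcal O_r}|x|^{2-n}|\nabla u|^2,\qquad\mathcal J=\int_{\mathcal O_1}|x|^{2-n}\big(|Dv|^2+(\partial_ru)^2\big).$$

**Lemma 4.1.** $\ \mathcal J\le C\big(\mathcal I(2)-\mathcal I(1)\big)+C\kappa\,\mathcal I(1)$.

*Proof.* Let $\eta\in C_c^{0,1}(B_2)$. Then $v\eta\in W^{1,2}_0(\mathcal O)$. By (3.1), approximation and Fatou's lemma,
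$$\int_{\mathcal O}|D(v\eta)|^2\le Q(v\eta)=\int_{\mathcal O}\big(v^2|\nabla\eta|^2-\eta^2v\,Lv\big).$$
Let $S$ be the symmetric part of $\nabla X$, and let $Y=\eta^2X$. The field
$$2(Y\cdot\nabla u)S\nabla u-(S\nabla u\cdot\nabla u)Y$$
has zero normal component on $\partial\mathcal O$. Integrating its divergence, with summation over repeated indices, we get
$$-\int2\eta^2v\,S:\nabla^2u=\int\Big(2\,\partial_iY^k\,u_kS_{ij}u_j-(\operatorname{div}Y)\,S\nabla u\cdot\nabla u+O(\kappa)|Y||\nabla u|^2\Big).$$
Together with (3.5) and (4.1), this gives
$$\begin{aligned}\int|D(v\eta)|^2\le{}&\int\Big((x\cdot\nabla u)^2|\nabla\eta|^2+2(x\cdot\nabla u)\,\nabla u\cdot\nabla\eta^2\Big)\\&+\int\big((2-n)\eta^2-x\cdot\nabla\eta^2\big)|\nabla u|^2+C\kappa\int\big(\eta^2+|x|^2|\nabla\eta|^2\big)|\nabla u|^2 .\end{aligned}$$

As in [CFRS], take $\eta=\max\{|x|,s\}^{(2-n)/2}\zeta$, where $\zeta\in C_c^\infty(B_2)$ equals 1 on $B_1$. The contribution of $B_s$ to the right-hand side tends to zero with $s$. On $B_1\setminus B_s$, the second integrand vanishes, and the first equals
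$$-\frac{(n-2)(10-n)}4\,|x|^{2-n}(\partial_ru)^2 .$$
This coefficient is negative for $3\le n\le9$. Letting $s\to0$, we obtain
$$\int_{\mathcal O_1}\Big(\big|D(|x|^{\frac{2-n}2}v)\big|^2+|x|^{2-n}(\partial_ru)^2\Big)\le C\big(\mathcal I(2)-\mathcal I(1)\big)+C\kappa\,\mathcal I(1).$$
The lemma now follows from the product rule for $D$ and the bound $|v|\le|x|(|\partial_ru|+C\kappa|\nabla u|)$. ∎

**Lemma 4.2.** *For every $\varepsilon\in(0,1)$ there are $\kappa_\varepsilon,C_\varepsilon>0$, depending only on $n$ and $\varepsilon$, such that for $\kappa\le\kappa_\varepsilon$,*
$$\mathcal I(1/2)\le C\varepsilon\,\mathcal I(1)+C_\varepsilon\,\mathcal J .$$

*Proof.* Let $G=\mathcal O\cap\{\frac14<|x|<2\}$ and $d=\operatorname{dist}(\cdot,\partial G)$. Take a Whitney covering of $G$ by balls $B^i$ of radii $r_i\le1$. Thus $r_i$ is comparable to $d$ on $B^i$, and the doubled balls $2B^i$ lie in $G$ and have bounded overlap. Let $\chi_i$ be a subordinate partition of unity with $|\nabla\chi_i|\le C/r_i$.

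Let $x_i$ be the centre of $B^i$. By (4.1), if $\kappa_\varepsilon$ is small, Lemma 3.2 applies to $u(x_i+r_i\,\cdot)$ with the field $X(x_i+r_i\,\cdot)/r_i$. The three norms in that lemma scale in the same way. Hence, for Lipschitz $\xi$,
$$\Big|\int\chi_i\xi\,\Delta u\Big|\le\Big(\varepsilon\|\nabla u\|_{L^2(2B^i)}+\delta^{-1}\|Dv\|_{L^2(2B^i)}\Big)\|\nabla(\chi_i\xi)\|_{L^2}.$$
Summing and using Cauchy–Schwarz, with all norms now in $L^2(G)$, we get
$$\Big|\int_G\xi\,\Delta u\Big|\le C\big(\varepsilon\|\nabla u\|+\delta^{-1}\|Dv\|\big)\big(\|\nabla\xi\|+\|\xi/d\|\big). \tag{4.2}$$

Let $\psi\ge0$ be a radial cutoff that equals 1 on $\{\frac12\le|x|\le1\}$ and is supported in $\{\frac25\le|x|\le\frac65\}$. Put $\xi=(u-c)\psi$. Here $c$ is the mean of $u$ on $G$ in the interior case, and $c=0$ in the boundary case. We claim that
$$\|u-c\|_{L^2(G\cap\operatorname{supp}\psi)}+\|\nabla\xi\|+\|\xi/d\|\le C\|\nabla u\|. \tag{4.3}$$
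In the interior case, this is Poincaré's inequality.

In the boundary case, use the coordinates $y=(x',x_n-\gamma(x'))$. For small $\kappa$, the half-annulus $\{y_n>0,\ \frac13<|y|<\frac32\}$ contains the image of $G\cap\operatorname{supp}\psi$ and lies in the image of $G$. Poincaré's inequality for functions vanishing on its flat part bounds the first two terms of (4.3). On $G\cap\operatorname{supp}\psi$ we have $d\ge y_n/C$. So the one-dimensional Hardy inequality in $y_n$ bounds the third term.

Integration by parts gives
$$\int_G\psi|\nabla u|^2=-\int_G\xi\,\Delta u-\int_G(u-c)\,\psi'\,\partial_ru .$$
By (4.2), (4.3) and Young's inequality,
$$\int_{\mathcal O_1\setminus\mathcal O_{1/2}}|\nabla u|^2\le C\varepsilon\int_G|\nabla u|^2+C_\varepsilon\int_G\big(|Dv|^2+(\partial_ru)^2\big).$$
Apply this at each scale $r=2^{-k}$, $k\ge1$, with $\phi$ rescaled accordingly. Multiply by $r^{2-n}$ and sum. The annuli $\{r/4<|x|<2r\}$ lie in $B_1$ and have bounded overlap, so the lemma follows. ∎

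**Energy decay.** Fix first $\varepsilon$ and then $\kappa$, both small and depending only on $n$. Lemmas 4.1 and 4.2 give
$$\mathcal I(1/2)\le\tfrac12\mathcal I(1)+C\big(\mathcal I(2)-\mathcal I(1)\big).$$
Since $\mathcal I$ is finite and nondecreasing, it follows that
$$\mathcal I(1/2)\le C\big(\mathcal I(2)-\mathcal I(1/2)\big).$$
This implies both $\mathcal I(2)\le C\int_{\mathcal O_2}|\nabla u|^2$ and $\mathcal I(1/2)\le\frac C{C+1}\mathcal I(2)$. Rescaling and iterating, we find $\alpha=\alpha(n)\in(0,1)$ such that
$$r^{2-n}\int_{\mathcal O_r}|\nabla u|^2\le\mathcal I(r)\le Cr^{2\alpha}\int_{\mathcal O_2}|\nabla u|^2\qquad(0<r\le1). \tag{4.4}$$

**The global estimate.** Let $u$ and $\Omega$ be as in Theorem B, first with $n\ge3$. Constants may now depend on $\Omega$. By elliptic regularity [GT, Chapter 9], $u\in W^{3,p}(\Omega)$ for all $p<\infty$. Extend $u$ by zero, and put
$$E(x,r)=r^{2-n}\int_{B_r(x)}|\nabla u|^2 .$$
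Near each boundary point, a rigid motion and a dilation by a factor depending only on $\Omega$ put us in the boundary case. So (4.4) gives
$$E(x,r)\le Cr^{2\alpha}\|\nabla u\|_{L^2(\Omega)}^2\qquad\text{for all }r>0, \tag{4.5}$$
whenever $x\in\partial\Omega$.

Now let $x\notin\partial\Omega$, and let $y$ be a nearest boundary point, at distance $d$. If $r\ge d/4$, then $B_r(x)\subset B_{5r}(y)$, and (4.5) follows. If $r<d/4$ and $x\in\Omega$, the interior case gives $E(x,r)\le C(r/d)^{2\alpha}E(x,d/2)$. If $r<d/4$ and $x\notin\Omega$, then $E(x,r)=0$. Thus (4.5) holds for all $x$.

Morrey's Dirichlet growth theorem now yields $\|u\|_{C^\alpha(\overline\Omega)}\le C\|\nabla u\|_{L^2}$. For $n\le2$, apply the same local argument to $u$ regarded as a stable solution in $\Omega\times\mathbb R^{3-n}$. Finally,
$$\|\nabla u\|_{L^2}^2=\int_\Omega uf(u)\le C\|\nabla u\|_{L^2}\|f(u)\|_{L^1},$$
which gives the second inequality. ∎

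## 5. Proof of Corollary C

**Part 1.** The extremal solution $u^*$ is the increasing limit, as $\lambda\uparrow\lambda^*<\infty$, of the minimal solutions $u_\lambda$. These are classical, stable and bounded in $L^1(\Omega)$; see [D] and [CFRS, §1.2].

For nonnegative nondecreasing nonlinearities, classical stable solutions of (1.1) in a $C^3$ domain satisfy
$$\|\nabla u\|_{L^2(\Omega)}\le C(\Omega)\|u\|_{L^1(\Omega)}.$$
This follows by covering from [CFRS, Propositions 2.5 and 5.5], which do not require convexity; see also [E1, Theorem 1.1]. By Theorem B, the $u_\lambda$ are uniformly bounded in $C^\alpha(\overline\Omega)$. Hence $u^*$ is classical.

**Part 2.** We adapt the approximation and uniqueness arguments of [BV, CFRS, PZZ]. Since $f(t)\ge-C(1+|t|)$, the solution $u$ is bounded below [GT, Theorem 8.15]. Let $m\le0$ be a lower bound.

Suppose that $u$ is unbounded above. Then $f$ is not affine on any half-line $[M,\infty)$. Otherwise $|f(u)|\le C(1+|u|)$, and $u$ would be bounded.

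Let $a=f'(m)$ and $\ell(t)=f(m)+a(t-m)$. We may replace $f$ by $\ell$ on $(-\infty,m]$. We have $f'(u)\ge a$, with strict inequality on a set of positive measure. By Fatou's lemma, stability extends to all test functions in $W^{1,2}_0$. Testing with the first Dirichlet eigenfunction gives $a<\lambda_1(\Omega)$. So there is $\underline u\in W^{1,2}_0$ with $-\Delta\underline u=\ell(\underline u)$, and $\underline u\le u$ by the maximum principle.

For $k\ge1$, let $f_k$ equal $f$ on $(-\infty,k]$, and continue it affinely with slope $f'(k)$. Then $f_k$ is globally Lipschitz and $\ell\le f_k\le f$. Monotone iteration between $\underline u$ and $u$ gives $u_k\in W^{1,2}_0$ with
$$-\Delta u_k=f_k(u_k),\qquad\underline u\le u_k\le u .$$
The solution $u_k$ is classical, since $f_k$ has linear growth. It is stable, since $f_k'(u_k)\le f'(u)$. Moreover,
$$\int\nabla u_k\cdot\nabla(u-u_k)=\int f_k(u_k)(u-u_k)\ge\int\ell(u_k)(u-u_k)\ge-C,$$
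with $C$ independent of $k$. So the $u_k$ are bounded in $W^{1,2}_0$. By Theorem B, $|u_k|\le M$ for some $M$ independent of $k$.

Fix $k>M$ and put $z=u-u_k\ge0$. Then $-\Delta z=h:=f(u)-f(u_k)$, and by convexity
$$az\le h\le f'(u)z .$$
By stability, $f'(u)z^2\in L^1$. Approximate $z$ in $W^{1,2}$ by bounded, compactly supported functions lying between $0$ and $z$. Dominated convergence gives $\int|\nabla z|^2=\int hz$. Therefore
$$\int f'(u)z^2\le\int|\nabla z|^2=\int hz\le\int f'(u)z^2 .$$
So $h=f'(u)z$ almost everywhere, which means that $f$ is affine on $[u_k(x),u(x)]$ for almost every $x$. Since $u$ is unbounded above, $f$ is affine on $[M,\infty)$. This is a contradiction. Thus $u$ is bounded, and hence classical. ∎
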